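\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}

\newcommand\R{{\mathbb R}}
\newcommand\OO{{\mathcal O}}
\newcommand\GG{{\mathcal G}}
\newcommand\one{{\mathbf 1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{rmq}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the energy critical wave equation in $3D$ moving Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the defocusing quintic wave equation with Dirichlet boundary conditions on a time dependent domain of $\R^3$ whose lateral boundary is timelike and merely Lipschitz. For all finite energy data we construct a global solution, continuous in the energy space, and we prove that it is unique among solutions with finite flux and square integrable normal derivative. Strichartz estimates are replaced by an $L^2$ estimate in proper time along arbitrary worldlines. The same results hold for all powers between the cubic and the quintic ones.
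\end{abstract}

\section{Introduction}
For the defocusing wave equation $\Box u+|u|^{p-1}u=0$ in $\R^3$, global existence with $p<5$ goes back to J\"orgens \cite{jo61}. The energy critical power $p=5$ was treated by Rauch \cite{ra81} for small energy, by Struwe \cite{st88} for radial data and by Grillakis \cite{gr90} for general smooth data. Shatah and Struwe \cite{shst94} then solved the equation in the energy space, using Strichartz estimates together with a dilation identity which prevents concentration. Both ingredients have been carried over to fixed smooth domains: by Smith and Sogge \cite{smso95} outside a strictly convex obstacle, and by Burq, Lebeau and Planchon \cite{blp08} on any smooth bounded domain, where the Strichartz estimates come from the spectral cluster bounds of \cite{smso07} (see also \cite{bss09}).

Much less is known when the domain moves, although the question dates from the sixties. The available results are of two kinds:
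\begin{itemize}
\item Lions \cite{li64} constructed weak solutions on expanding domains, and Cooper and Bardos \cite{coba73} did so for timelike boundaries (see also \cite{come72}). These are compactness arguments. Uniqueness of finite energy solutions, there and in later works such as \cite{in74,mms17,na20}, requires $p\leq 3$, so that the nonlinearity maps $H^1$ to $L^2$. We refer to \cite{lmrs22,blm26} for recent work on such domains and further references;
\item Blair \cite{bl17} proved Strichartz estimates for time dependent metrics near a smooth timelike boundary, provided that this boundary is strictly concave.
\end{itemize}
To our knowledge the whole range $3<p\leq5$ has remained open on general moving domains, even for smooth motions.

Our purpose is to settle this range, for boundaries which are only Lipschitz in space and time. A moving domain has no spectral resolution and no conserved energy. Moreover, straightening a Lipschitz boundary produces coefficients which are merely bounded functions of $(t,x)$, so that no parametrix is available either. We therefore do without Strichartz estimates, and work with norms in which time is integrated first. Such norms were used on fixed domains in \cite{blp08,ivpl10}, and in connection with Kirchhoff's formula in \cite{bego14}. Here the lines $x=\mathrm{const}$ are replaced by all timelike curves $t\mapsto(t,X(t))$. The model estimate, for the free wave with data $(0,u_1)$, is
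\begin{equation}\label{eq:model}
\int_0^\infty |u(t,X(t))|^2\sqrt{1-|\dot X(t)|^2}\,dt\lesssim\|u_1\|^2_{L^2}.
\end{equation}
To see why it holds, apply the Cauchy-Schwarz inequality to Kirchhoff's formula:
$$
|u(t,X(t))|^2\lesssim\Big(\int_{\mathbb S^2}\frac{d\omega}{1-\dot X\cdot\omega}\Big)\ \frac d{dt}\int_{|y-X(t)|<t}u_1^2\,dy .
$$
The first factor is $O((1-|\dot X|^2)^{-1/2})$, and the second one is the derivative of a bounded increasing function. Our proof develops this computation in three steps:
\begin{itemize}
\item we extend the solution by zero, which turns the boundary into a source with an $L^2$ density. Each dyadic distance to this source contributes a term obeying \eqref{eq:model}. Keeping the distances larger than $2^{-J}$, we get the analogue of \eqref{eq:model} with a constant $O(J)$, outside a set which carries only $O(2^{-J})$ of the integral of $|u|^{p+1}$;
\item such a bound comes with a foliation of spacetime by achronal hypersurfaces. Along this foliation, the energy of the linearized equation grows locally by a factor $O(e^{\varepsilon J})$, with $\varepsilon$ small. The gain $2^{-J}$ beats this growth, and uniqueness follows as in Yudovich's theorem \cite{yu63} (see \cite{jmr00} for a similar use of an estimate with a logarithmic loss);
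\item we show that weak limits of approximate solutions do not concentrate, by the dilation argument of \cite{shst94,blp08}. They thus belong to the uniqueness class, and continuity in time follows from uniqueness.
\end{itemize}
\begin{rmq}
There is no room in the first two steps. The second one needs the proper time weight in \eqref{eq:model}, which is exactly the weight that the boundary term allows, and it would fail with $J^{1+\delta}$ in place of $J$. The positivity of the fundamental solution is used throughout, so that the argument does not extend to higher dimensions.
\end{rmq}

\section{Statement of results}
We write $z=(t,x)$, $x=(x',x_3)$, $\partial=(\partial_t,\nabla)$ and $\Box=\partial_t^2-\Delta$. For an open set $\OO\subset\R^{1+3}$, we denote by $\Sigma$ its boundary, by $d\Sigma$ the surface measure, and by $\Omega_t$ the section of $\OO$ at time $t$. Functions are real valued and are extended by zero outside $\OO$.
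\begin{dfn}
A model domain is a set $\{x_3>\varphi(t,x')\}$, in some orthonormal coordinates of $\R^3$, where $\varphi$ is Lipschitz on $\R^{1+2}$ and, for some $a\in\R^2$ and $\kappa<1$,
\begin{equation}\label{eq:timelike}
|a|^2+|\partial_t\varphi+a\cdot\nabla_{x'}\varphi|^2\leq\kappa^2\quad\text{a.e.}
\end{equation}
We call $\OO$ a timelike Lipschitz domain if it coincides with a model domain near each point of $\Sigma$, and if $\Sigma\cap\{|t|\leq T\}$ is compact for all $T$.
\end{dfn}
Condition \eqref{eq:timelike} says that the boundary is swept by the curves
\begin{equation}\label{eq:curves}
\sigma\mapsto(\sigma,X(\sigma,y')),\qquad X(\sigma,y')=(y'+\sigma a,\varphi(\sigma,y'+\sigma a)),\quad y'\in\R^2,
\end{equation}
whose speed is at most $\kappa$. It holds locally for every $C^1$ timelike boundary (take $a=0$ and $x_3$ in the normal direction), and for a Lipschitz body in $C^1$ translation at any speed less than $1$. The Lipschitz constant may be large, and the velocity of the boundary may be discontinuous everywhere. The sections may be bounded or exterior domains.

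For $3<p\leq5$ and $f(u)=|u|^{p-1}u$, we study
\begin{equation}\label{eq:nlw}
\Box u+f(u)=0\ \text{ in }\OO,\qquad u_{|\Sigma}=0,\qquad (u,\partial_tu)_{|t=0}=(u_0,u_1).
\end{equation}
Let $\Theta$ be the set of $1$-Lipschitz functions $\theta:\R^3\to\R$. Their graphs $t=\theta(x)$ are the achronal hypersurfaces, and include the forward and backward light cones. We set $u_\theta(x)=u(\theta(x),x)$. When $\partial_tu\in L^2_{loc}$, we always choose a Borel representative which is continuous in $t$ for a.e. $x$, so that $u_\theta$ is well defined.
\begin{dfn}\label{dfnadm}
A function $u$ is an admissible solution in an open set $D\subset\R^{1+3}$ if it vanishes on $D\setminus\OO$ and
\begin{itemize}
\item[(i)] (finite flux) for all $\chi\in C_0^\infty(D)$, $\partial(\chi u)\in L^\infty_tL^2_x$ and $\sup_{\theta\in\Theta}\|\nabla(\chi u)_\theta\|_{L^2(\R^3)}<\infty$;
\item[(ii)] ($L^2$ normal derivative) $\Box u+f(u)=g\,d\Sigma$ in $\mathcal D'(D)$, with $g\in L^2_{loc}(\Sigma\cap D)$;
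\item[(iii)] (non concentration) if $p=5$, then for all $(t_0,x_0)\in D$,
$$
\lim_{r\to0}\ \sup_{|t-t_0|<r}\int_{|x-x_0|<r}u^6(t,x)\,dx=0 .
$$
\end{itemize}
\end{dfn}
By (i) and (ii), $(u,\partial_tu)$ is weakly continuous in time with values in $H^1_{loc}\times L^2_{loc}$, so that Cauchy data make sense. Condition (iii) is automatic if $u\in C_t(H^1)$. Set $\mathcal E(t)=\int(|\partial u|^2+u^2+|u|^{p+1})(t,x)\,dx$.

\begin{thm}\label{thmglobal}(Global existence and uniqueness)
Let $\OO$ be a timelike Lipschitz domain, $3<p\leq5$, and $(u_0,u_1)\in H^1_0(\Omega_0)\times L^2(\Omega_0)$. Then \eqref{eq:nlw} has exactly one admissible solution in $\R^{1+3}$. It satisfies
$$
(u,\partial_tu)\in C(\R,H^1(\R^3)\times L^2(\R^3)),\qquad\sup_{|t|\leq T}\mathcal E(t)\leq C(\OO,T)\,\mathcal E(0).
$$
For each $t$, the map $(u_0,u_1)\mapsto(u,\partial_tu)(t)$ is sequentially continuous for the weak topology of $H^1\times L^2$. If $\Sigma$ is $C^{1,1}$, it is also continuous for the strong topology.
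\end{thm}
The uniqueness part is local. Let $D(z_0,R)=\{|t-t_0|+|x-x_0|<R\}$.
\begin{thm}\label{thmuniq}
Let $\OO$ be a timelike Lipschitz domain or a model domain. Two admissible solutions in $D(z_0,R)$ which have the same Cauchy data at $t=t_0$ coincide.
\end{thm}
\begin{rmq}
The admissible class contains the usual one, $C_t(H^1\times L^2)\cap L^p_{t,loc}L^{2p}_x$; see Remark \ref{rmqSS}. We do not prove that our solutions belong to $L^5_{t,loc}L^{10}_x$ when $p=5$. Nor do we prove that the flow is strongly continuous when $\Sigma$ is only Lipschitz.
\end{rmq}

\section{Worldline estimates}\label{secworld}
It is convenient to describe estimates like \eqref{eq:model} through the increasing function which proves them.
\begin{dfn}
A time function is a bounded, non negative $\tau\in W^{1,1}_{loc}(\R^{1+3})$ such that $\partial_t\tau\geq|\nabla\tau|$ a.e. With $\gamma(\beta)=(1-|\beta|^2)^{-1/2}$, we set
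\begin{equation}\label{eq:Lambda}
\Lambda\tau=\big((\partial_t\tau)^2-|\nabla\tau|^2\big)^{\frac12}=\inf_{|\beta|<1}\gamma(\beta)\,(\partial_t+\beta\cdot\nabla)\tau .
\end{equation}
For $h$ measurable and $m\geq0$ Borel, we define
$$
\|h\|_Y^2=\inf\{\|\tau\|_\infty:\ \tau\text{ time function},\ h^2\leq\Lambda\tau\text{ a.e.}\},\qquad[m]=\sup_{\theta\in\Theta}\int_{\R^3}m_\theta\,dx .
$$
\end{dfn}
If $\tau$ is smooth, \eqref{eq:Lambda} shows that the integral of $\Lambda\tau$ in proper time along any timelike curve is at most $\|\tau\|_\infty$. It also shows that $\Lambda$ is superadditive, from which
\begin{equation}\label{eq:triangle}
\Big\|\sum_n|h_n|\Big\|_Y\leq\sum_n\|h_n\|_Y .
\end{equation}
Indeed, if $h_n^2\leq\Lambda\tau_n$, $\|\tau_n\|_\infty\leq c_n^2$ and $c=\sum c_n<\infty$, then $(\sum|h_n|)^2\leq\Lambda(c\sum\tau_n/c_n)$. The last series converges in $W^{1,1}_{loc}$ because $\int\partial_t\tau_n\,dt\leq c_n^2$.

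We regularize a time function by mollifying it at scale $\varepsilon$ and adding $\varepsilon t$. The resulting $\tau_\varepsilon$ is smooth, $\partial_t\tau_\varepsilon\geq|\nabla\tau_\varepsilon|+\varepsilon$, and $(\tau_\varepsilon,\partial\tau_\varepsilon)\to(\tau,\partial\tau)$ a.e. Each level set $\{\tau_\varepsilon=s\}$ is the graph of a bounded $\theta^s\in\Theta$, and changing variables at fixed $x$ gives
\begin{equation}\label{eq:coarea}
\int m\,\partial_t\tau_\varepsilon\,dz=\int_\R\int_{\R^3}m_{\theta^s}\,dx\,ds .
\end{equation}
If $m$ is supported in $|t|\leq T$, only an interval of $s$ of length $\|\tau\|_\infty+2\varepsilon T$ contributes. As $\Lambda\tau\leq\partial_t\tau$, Fatou's lemma yields
\begin{equation}\label{eq:duality}
\int h^2m\,dz\leq\|h\|_Y^2\,[m].
\end{equation}

In the next two statements $u$ is an admissible solution near $z_0$, and $B_r$ is the Euclidean ball of $\R^{1+3}$ with center $z_0$ and radius $r$. Near any point, $\OO$ coincides with a model domain (a half-space if $z_0\notin\Sigma$), so we may assume that $\OO$ is a model domain. Implicit constants depend only on $\kappa$ and on the Lipschitz constant of $\varphi$.
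\begin{lemma}\label{lemsmall}
We have $[\,|u|^{\frac32(p-1)}\one_{B_r}]\to0$ as $r\to0$.
\end{lemma}
The proof is given in the Appendix. The main result of this section is the following.
\begin{thm}\label{thmworld}
There exists $C_0$ with the following property. For all $r$ small enough there is a constant $C_r$ such that, for every integer $J\geq1$, one can find a measurable set $N_J\subset B_r$ with
\begin{equation}\label{eq:world}
\|u\one_{B_r\setminus N_J}\|_Y^2\leq C_r+C_0J,\qquad\int_{N_J}|u|^{p+1}\,dz\leq C_r2^{-J}.
\end{equation}
\end{thm}

\subsection{Sources in the interior}
Let $\GG=\delta(t-|x|)/(4\pi|x|)$ be the forward fundamental solution. If $\mu$ is a finite positive measure, the mass $\tau=\mu*\one_{\{t>|x|\}}$ of the causal past (a volume function in the sense of Geroch \cite{ge70}) satisfies $0\leq\tau\leq\mu(\R^{1+3})$ and
\begin{equation}\label{eq:geroch}
(\partial_t+\beta\cdot\nabla)\tau=\mu*\Big(\big(1-\beta\cdot\tfrac x{|x|}\big)\,\delta(t-|x|)\Big).
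\end{equation}
\begin{lemma}\label{lemint}
Let $U$ be a compactly supported Borel function with $\|\nabla U_\theta\|^2_{L^2}\leq\Phi$ for all $\theta\in\Theta$. Then
$$
\|\GG*|hU|\,\|_Y\lesssim\Phi^{\frac12}\|h\|_{L^2(\R^{1+3})}.
$$
\end{lemma}
\begin{proof}
Fix $z=(t,x)$. Its backward light cone is the graph of $\theta(y)=t-|x-y|$, and we write $x-y=\rho\omega$ with $\omega\in\mathbb S^2$. The $L^2(\mathbb S^2)$ norm of $(1-\beta\cdot\omega)^{-1}$ is $\sqrt{4\pi}\,\gamma(\beta)$. By the embedding $H^1(\mathbb S^2)\subset L^4(\mathbb S^2)$ and Hardy's inequality,
\begin{equation}\label{eq:hardy}
\int\frac{U_\theta^2\,dy}{\rho^2(1-\beta\cdot\omega)}\lesssim\gamma(\beta)\int_0^\infty\|U_\theta(x-\rho\,\cdot)\|^2_{H^1(\mathbb S^2)}\,d\rho\lesssim\gamma(\beta)\Phi .
\end{equation}
Take $\mu=h^2dz$. By \eqref{eq:geroch}, $\tau$ is a time function, and $(\partial_t+\beta\cdot\nabla)\tau(z)=\int h_\theta^2\,(1-\beta\cdot\omega)\,dy$ for a.e. $z$ and all $\beta$. The Cauchy-Schwarz inequality and \eqref{eq:hardy} give
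$$
(\GG*|hU|)^2(z)=\Big(\int\frac{|h_\theta U_\theta|}{4\pi\rho}\,dy\Big)^2\lesssim\Phi\,\gamma(\beta)\,(\partial_t+\beta\cdot\nabla)\tau(z),
$$
and we take the infimum over $\beta$.
\end{proof}

\subsection{Sources on the boundary}
For $j\in\mathbb Z$, let $\GG_j$ be the restriction of $\GG$ to $2^{-j-1}<|x|\leq2^{-j}$.
\begin{lemma}\label{lembord}
Let $g\in L^2(\Sigma)$ and $H_j=\GG_j*(|g|\,d\Sigma)$. For any finite set $\mathcal J\subset\mathbb Z$,
\begin{equation}\label{eq:bord}
\Big\|\sum_{j\in\mathcal J}H_j\Big\|_Y\lesssim(\#\mathcal J)^{\frac12}\|g\|_{L^2(\Sigma)},\qquad\|H_j\|_{L^2(\R^{1+3})}\lesssim2^{-\frac32j}\|g\|_{L^2(\Sigma)} .
\end{equation}
\end{lemma}
\begin{proof}
We parametrize $\Sigma$ by \eqref{eq:curves}, and we may replace $d\Sigma$ by the comparable measure $d\sigma\,dy'$. For fixed $(x,y')$, the map $\sigma\mapsto t=\sigma+|x-X(\sigma,y')|$ is bi-Lipschitz, with derivative in $[1-\kappa,1+\kappa]$. Let $\sigma(z,y')$ be its inverse, the retarded time. At this time we write $x-X=\rho\omega$ with $\omega\in\mathbb S^2$, and we set $d\nu_z=\partial_t\sigma(z,y')\,dy'\leq(1-\kappa)^{-1}dy'$. Testing against a function of $z$ and changing variables from $\sigma$ to $t$, we get the Li\'enard-Wiechert formula: for non negative $h$ and $\Psi$,
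\begin{equation}\label{eq:LW}
(h\,d\sigma dy')*\big(\Psi(x)\delta(t-|x|)\big)=\int_{\R^2}h(\sigma(z,y'),y')\,\Psi(\rho\omega)\,d\nu_z .
\end{equation}
In particular the left hand side is a function of $z$. For $\mu=g^2d\sigma dy'$, it follows from \eqref{eq:geroch} that $\tau$ is a time function, with $(\partial_t+\beta\cdot\nabla)\tau=\int g^2(1-\beta\cdot\omega)\,d\nu_z$ a.e.

We claim that, uniformly in $j$ and $z$,
\begin{equation}\label{eq:sector}
\int_{2^{-j-1}<\rho\leq2^{-j}}\frac{d\nu_z}{\rho^2(1-\beta\cdot\omega)}\lesssim\gamma(\beta).
\end{equation}
Write $\beta=|\beta|\omega_0$ with $|\omega_0|=1$. Then
$$
1-\beta\cdot\omega=1-|\beta|+\tfrac12|\beta||\omega-\omega_0|^2\gtrsim\gamma(\beta)^{-2}+|\omega-\omega_0|^2 .
$$
Since $\sigma=t-\rho$, the first two components of $X=x-\rho\omega$ read $y'=x'-ta+\rho(a-\omega')$. Hence the points $y'$ for which $\rho\leq2^{-j}$ and $|\omega-\omega_0|\leq\alpha\leq4$ lie within $\alpha2^{-j}$ of a segment of length at most $2^{1-j}$. They fill an area $O(\alpha4^{-j})$. Splitting according to $\alpha=2^l/\gamma(\beta)$, $l\geq0$, we bound the left hand side of \eqref{eq:sector} by $C\sum_\alpha\alpha^{-1}$, and the claim follows.

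By \eqref{eq:LW}, \eqref{eq:sector} and the Cauchy-Schwarz inequality,
$$
\Big(\sum_{j\in\mathcal J}H_j\Big)^2\lesssim\#\mathcal J\ \gamma(\beta)\,(\partial_t+\beta\cdot\nabla)\tau ,
$$
which gives the first estimate. With $\beta=0$ we also have $H_j^2\lesssim\int_{\rho\leq2^{-j}}g^2\,d\nu_z$. By \eqref{eq:LW}, the integral in $z$ of the right hand side is $\frac{4\pi}32^{-3j}\|g\|^2_{L^2}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thmworld}}
Fix a cut-off $\chi_0\geq0$, equal to $1$ near $z_0$ and supported where $u$ is admissible. The function $U=\chi_0(1+|u|)$ satisfies the assumption of Lemma \ref{lemint} for some $\Phi$. Let $r\leq1/4$ be such that $\chi_0=1$ on $B_{2r}$, and set
$$
V=|u|^{p-1}\one_{B_{2r}},\qquad\eta=[V^{\frac32}],\qquad Kh=\GG*(Vh).
$$
Since $p\leq5$, we have $V\leq V^{3/4}U$. We first show that $K$ is small in two norms. By Lemma \ref{lemint} and \eqref{eq:duality},
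$$
\|Kh\|_Y\lesssim\Phi^{\frac12}\|V^{\frac34}h\|_{L^2}\leq(\Phi\eta)^{\frac12}\|h\|_Y .
$$
Next, the Cauchy-Schwarz inequality and \eqref{eq:hardy} with $\beta=0$ give $\GG*V\lesssim(\Phi\eta)^{1/2}$ pointwise. The same bound holds for the backward fundamental solution $\check\GG$. Therefore
$$
\int V(Kh)^2\leq\|\GG*V\|_\infty\int V\,\GG*(Vh^2)=\|\GG*V\|_\infty\int Vh^2\,(\check\GG*V)\lesssim\Phi\eta\int Vh^2 .
$$
By Lemma \ref{lemsmall}, for $r$ small $K$ has norm at most $1/2$ on $Y$ and on $L^2(Vdz)$.

Let $\chi\in C_0^\infty(B_{2r})$, with $0\leq\chi\leq1$ and $\chi=1$ on $B_r$. Then
$$
\chi u=\GG*\big([\Box,\chi]u+\chi g\,d\Sigma-V\chi u\big).
$$
Define $H_j$ from $\chi g$. The ball $B_{2r}$ has diameter at most $1$, so only $j\geq0$ contributes there. Hence $|\chi u|\leq H^\flat+H^\sharp+K|\chi u|$ a.e., where
$$
H^\flat=\GG*|[\Box,\chi]u|+\sum_{0\leq j<J}H_j,\qquad H^\sharp=\sum_{j\geq J}H_j .
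$$
The operator $K$ is positive, so we may iterate this inequality. As $\chi u\in L^2(Vdz)$, the remainder $K^n|\chi u|$ tends to $0$ in that space; and $\chi u=0$ where $V=0$. We obtain
$$
|\chi u|\leq u^\flat+u^\sharp\quad\text{a.e.},\qquad u^\flat=\sum_{n\geq0}K^nH^\flat,\quad u^\sharp=\sum_{n\geq0}K^nH^\sharp .
$$
The commutator $[\Box,\chi]u$ is in $L^2$, and $U\geq1$ on its support. Lemmas \ref{lemint}, \ref{lembord} and \eqref{eq:triangle} thus give
$$
\|u^\flat\|_Y\leq C_r+CJ^{\frac12}\|\chi_0g\|_{L^2(\Sigma)}.
$$
On the other hand, by H\"older's inequality, \eqref{eq:duality} and \eqref{eq:bord},
$$
\int VH_j^2\leq\Big(\int V^{\frac32}H_j^2\Big)^{\frac23}\Big(\int H_j^2\Big)^{\frac13}\lesssim\eta^{\frac23}\,2^{-j}\|\chi_0g\|^2_{L^2(\Sigma)},
$$
so that $\int V(u^\sharp)^2\leq C_r2^{-J}$. Set $N_J=\{z\in B_r:|u|>2u^\flat\}$. We have $|u|\leq2u^\flat$ on $B_r\setminus N_J$, and $|u|^{p+1}=Vu^2\leq4V(u^\sharp)^2$ on $N_J$. This proves \eqref{eq:world}.

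\section{Uniqueness}
In this section we prove Theorem \ref{thmuniq}. We begin with identities on smooth domains, which will also serve for existence.

\subsection{Energy identities}\label{secenergy}
Let $\OO$ be a model domain. Mollifying $\varphi$ at scale $1/k$ and adding $C/k$, we obtain smooth functions $\varphi_k\geq\varphi$ which converge uniformly to $\varphi$. They have the same Lipschitz bound, and satisfy \eqref{eq:timelike} by convexity. Let $\psi=x_3-\varphi_k$ and $\OO_k=\{\psi>0\}\subset\OO$.

In the variables $(t,x'-ta,\psi)$, the Dirichlet problem for $\Box u=h$ on $\OO_k$ is a hyperbolic mixed problem with smooth coefficients on a half-space. We use its classical theory (\cite{ik68}, \cite[Section 24.1]{ho85}). For data in $H^1_0\times L^2$ and $h\in L^1_{t,loc}L^2_x$ there is a unique solution, which is continuous in $H^1\times L^2$ and propagates at speed at most $1$. It is smooth up to the boundary if the data and $h$ are in $C_0^\infty$.

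Consider a solution of $\Box u+F'(u)=h$ on $\OO_k$, where $F\geq0$, $F(0)=0$ and $|F''(s)|\leq Cs^2$. Set
$$
e=\tfrac12|\partial u|^2+F(u),\qquad P=-\partial_tu\,\nabla u,\qquad S=\nabla u\otimes\nabla u+((\partial_tu)^2-e)\,\mathrm{Id}.
$$
By \eqref{eq:timelike}, $|\partial_t\psi|\leq\kappa|\nabla\psi|$, so that $q=|\nabla\psi|^2-(\partial_t\psi)^2\geq1-\kappa^2$. On the boundary $\partial u=\partial_3u\,\partial\psi$. Introducing the positive measure $\varpi=\frac12q(\partial_3u)^2\delta(\psi)$, we find that the extension by zero satisfies, on $\R^{1+3}$,
\begin{gather}
\Box u+F'(u)=h-q\,\partial_3u\,\delta(\psi),\label{eq:jump}\\
\partial_te+\dive P=h\,\partial_tu-\varpi\,\partial_t\psi,\qquad\partial_tP+\dive S=-h\nabla u+\varpi\nabla\psi .\label{eq:stress}
\end{gather}
These identities, and their integrated forms below, are first obtained for smooth functions. They extend to finite energy solutions by density, viewing $h-F'(u)$ as a source in $L^1_{t,loc}L^2_x$.

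Choose $b=(a,b_3)$ with $b_3>0$ and $|b|=(1+\kappa)/2$. The timelike vector field $Z=\partial_t+b\cdot\nabla$ satisfies $Z\psi\geq(1-\kappa)/2$, and \eqref{eq:stress} gives
\begin{equation}\label{eq:Z}
\partial_t(e-b\cdot P)+\dive(P-Sb)+(Z\psi)\,\varpi=h\,Zu .
\end{equation}
As $|P|\leq e$, the density $e-b\cdot P$ is comparable to $e$. The class of model domains is invariant under $t\to-t$. Hence, with $E(t)=\int e\,dx$, we get for any $t_0$
\begin{equation}\label{eq:energy}
\sup_tE(t)+\varpi(\R^{1+3})\lesssim E(t_0)+\int|h||\partial u|\,dz .
\end{equation}
The bound on $\varpi$ is the usual hidden regularity of the normal derivative \cite{llt86}. Finally, on the graph of $\theta\in\Theta$,
\begin{equation}\label{eq:fluxdens}
e-P\cdot\nabla\theta=\tfrac12|\nabla u_\theta|^2+\tfrac12(1-|\nabla\theta|^2)(\partial_tu)^2+F(u).
\end{equation}
Integrating the first identity in \eqref{eq:stress} between a time slice and the graph, we see that $\|\nabla u_\theta\|^2_{L^2}$ is also bounded by the right hand side of \eqref{eq:energy}, uniformly over bounded $\theta\in\Theta$.

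\subsection{The linear equation with a potential}
\begin{prop}\label{proplin}
Let $\OO$ be a model domain, $\tau$ a time function and $m\geq0$ a Borel function with $[m^3]<\infty$. Let $W$ be bounded and compactly supported, with $|W|\leq m\Lambda\tau$ a.e. For $\zeta\in C_0^\infty(\OO)$ there is a solution of $\Box v+Wv=\zeta$ in $\OO$ which vanishes outside $\OO$ and outside the causal past of $\supp\zeta$, and such that
\begin{equation}\label{eq:lin}
\|\partial v\|_{L^\infty_tL^2(\R^3)}+\|v\|_{L^\infty_tL^6(\R^3)}\leq C\exp\big(C[m^3]^{\frac13}\|\tau\|_\infty\big)\|\zeta\|_{L^1_tL^2_x},
\end{equation}
where $C$ depends only on $\OO$.
\end{prop}
\begin{proof}
We may assume $[m^3]>0$. We reverse time, which changes $\tau$ into $\|\tau\|_\infty-\tau(-t,x)$, and look for a solution supported in the future of $\supp\zeta$. It is enough to prove \eqref{eq:lin} on $\OO_k$, uniformly in $k$, and to take a weak limit. On $\OO_k$ the solution exists because $W$ is bounded. We apply Subsection \ref{secenergy} to $v$, with $F=0$ and $h=\zeta-Wv$.

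We multiply \eqref{eq:Z} by $\exp(-\lambda\tau_\varepsilon)$, in the manner of Alinhac's ghost weights \cite{al01}. Let $n=-\nabla\tau_\varepsilon/\partial_t\tau_\varepsilon$, which equals $\nabla\theta^s$ on $\{\tau_\varepsilon=s\}$, and let $Q(b)=e-b\cdot P-n\cdot(P-Sb)$. Integrating and dropping positive terms, we get
$$
\lambda\int\exp(-\lambda\tau_\varepsilon)\,Q(b)\,\partial_t\tau_\varepsilon\,dz\leq2\int\exp(-\lambda\tau_\varepsilon)|h||\partial v|\,dz .
$$
The function $Q$ is affine, and it is non negative on the closed unit ball by the dominant energy condition. Thus $Q(b)\geq(1-|b|)Q(0)$. By \eqref{eq:fluxdens}, $Q(0)$ controls both $|\nabla v_{\theta^s}|^2$ and $(1-|n|^2)|\partial v|^2$. Since $v_{\theta^s}$ has compact support, the H\"older and Sobolev inequalities give, for a.e. $s$,
$$
\int\big(m|v|\sqrt{1-|n|^2}\,|\partial v|\big)_{\theta^s}\,dx\lesssim[m^3]^{\frac13}\int Q(0)_{\theta^s}\,dx .
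$$
Now $\Lambda\tau_\varepsilon=\sqrt{1-|n|^2}\,\partial_t\tau_\varepsilon$. We multiply by $\exp(-\lambda s)$, use \eqref{eq:coarea} on both sides, and let $\varepsilon\to0$. Fatou's lemma yields
$$
\int\exp(-\lambda\tau)|Wv||\partial v|\,dz\leq\frac{C[m^3]^{\frac13}}\lambda\int\exp(-\lambda\tau)\big(|\zeta|+|Wv|\big)|\partial v|\,dz .
$$
All terms are finite. With $\lambda=2C[m^3]^{1/3}$ the last one is absorbed, and therefore
$$
\int|h||\partial v|\,dz\leq2\exp(\lambda\|\tau\|_\infty)\,\|\zeta\|_{L^1_tL^2_x}\|\partial v\|_{L^\infty_tL^2_x}.
$$
We conclude by \eqref{eq:energy} and the Sobolev inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thmuniq}}\label{secproofuniq}
Let $u,\tilde u$ be the two solutions. By symmetry we only consider $t\geq t_0$. Fix $R'<R$, set $D'=D(z_0,R')$, and let $t_1\in[t_0,t_0+R']$ be the largest time such that $u=\tilde u$ in $D'\cap\{t_0<t<t_1\}$. Suppose that $t_1<t_0+R'$. By weak continuity, the Cauchy data agree on $D'\cap\{t=t_1\}$. We shall prove that $w=(u-\tilde u)\one_{t>t_1}$ vanishes in $D'$ near each point $z_1\in\overline{D'}\cap\{t=t_1\}$. By compactness, this contradicts the definition of $t_1$.

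The balls $B_r$ are now centered at $z_1$, and we may assume that $\OO$ is a model domain. Let $M=\max(|u|,|\tilde u|)\one_{B_r}$. On $B_r$ we write $f(u)-f(\tilde u)=V(u-\tilde u)$, with $0\leq V\leq5M^{p-1}$. Then
\begin{equation}\label{eq:w}
\Box w+Vw=0\quad\text{in }B_r\cap D'\cap\OO .
\end{equation}
Theorem \ref{thmworld} provides sets $N_J$ and $\tilde N_J$ for $u$ and $\tilde u$. Let
$$
N=\big(N_J\cap\{|u|\geq|\tilde u|\}\big)\cup\big(\tilde N_J\cap\{|u|<|\tilde u|\}\big)\cup\{M>L\},
$$
where $L$ is so large that $\int_{M>L}M^{p+1}\leq2^{-J}$. Outside $N$ we have $M\leq|u|\one_{B_r\setminus N_J}+|\tilde u|\one_{B_r\setminus\tilde N_J}$. Moreover $\|\one_{B_r}\|_Y^2\leq2r$, as one sees by truncating the function $t$. Hence there is a time function $\tau$ with
$$
(1+M)^2\one_{B_r\setminus N}\leq\Lambda\tau,\qquad\|\tau\|_\infty\leq C_r+C_1J,\qquad\int_NM^{p+1}\leq C_r2^{-J},
$$
where $C_1$ depends neither on $r$ nor on $J$. The potential $W=V\one_{B_r\setminus N}$ is bounded, and $W\leq m\Lambda\tau$ with $m=5M^{(p-1)/2}$. By Lemma \ref{lemsmall}, we may fix $r$ so small that $C[m^3]^{1/3}C_1\leq\frac12\log2$, where $C$ is the constant in \eqref{eq:lin}.

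Let $\zeta\in C_0^\infty(B_{r/4}\cap D'\cap\OO\cap\{t>t_1\})$, and let $v$ be given by Proposition \ref{proplin}. Then $\|v\|_{L^\infty_tL^6_x}\leq C_{r,\zeta}2^{J/2}$. The set $\supp v\cap\{t\geq t_1\}$ is a compact subset of $B_r\cap D'$, and we take $\chi\in C_0^\infty(B_r\cap D')$ equal to $1$ near it. The functions $\chi v$ and $\chi w$ belong to $H^1\cap L^6(\R^{1+3})$ and vanish outside $\OO$. Translating them in the $x_3$ direction and mollifying, we see that they are limits in this space of functions in $C_0^\infty(B_r\cap D'\cap\OO)$. As $Vw\in L^{6/5}(B_r)$, we may test \eqref{eq:w} with $\chi v$, and the equation for $v$ with $\chi w$. The terms containing $\partial\chi$ vanish, and subtracting gives
$$
\Big|\int w\zeta\Big|=\Big|\int_NVwv\Big|\leq10\Big(\int_NM^{p+1}\Big)^{\frac p{p+1}}\|v\|_{L^{p+1}(B_r)}\leq C_{r,\zeta}\,2^{-\frac34J}\,2^{\frac J2}.
$$
Letting $J\to\infty$, we get $w=0$ in $B_{r/4}\cap D'$. This completes the proof.

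\begin{rmq}\label{rmqSS}
With $V=W=0$, the same duality gives uniqueness of finite energy solutions of the linear Dirichlet problem. Suppose that $u$ solves \eqref{eq:nlw} and belongs to $C_t(H^1\times L^2)\cap L^p_{t,loc}L^{2p}_x$. For a cut-off $\chi$ with small support, $\chi u$ solves the linear problem on a model domain, with a source in $L^1_tL^2_x$. It is therefore the weak limit of the corresponding solutions on $\OO_k$, and it inherits (i) and (ii) from them as in Subsection \ref{secapprox} below. So $u$ is admissible.
\end{rmq}

\section{Global existence}
We now prove Theorem \ref{thmglobal}. Until the last subsection, $\OO$ is a model domain.

\subsection{Approximate solutions}\label{secapprox}
We truncate the nonlinearity to cubic growth, which preserves the sign needed in the dilation identity:
$$
F_k(s)=\frac{|s|^{p+1}}{p+1}\Big(1+\frac{s^2}{k^2}\Big)^{-\frac{p-3}2},\qquad4F_k(s)\leq sF_k'(s)\leq|s|^{p+1},\qquad|F_k''(s)|\leq C_ks^2 .
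$$
The map $u\mapsto F_k'(u)$ is Lipschitz from bounded sets of $H^1$ to $L^2$. By contraction and \eqref{eq:energy}, the Dirichlet problem for $\Box u_k+F_k'(u_k)=0$ on $\OO_k$ is globally solvable in the energy space. We denote by $e_k,P_k,S_k,\varpi_k$ the quantities attached to $u_k$.
\begin{prop}\label{propapprox}
Assume that, along a sequence $k\to\infty$, the data of $u_k$ converge weakly in $H^1\times L^2$ to $(u_0,u_1)$. Then $u_k$ converges in $C_{t,loc}(L^2_{loc})$ to an admissible solution $u$ in $\R^{1+3}$ with data $(u_0,u_1)$. Moreover $(u_k,\partial_tu_k)(t)\rightharpoonup(u,\partial_tu)(t)$ in $H^1\times L^2$ for every $t$.
\end{prop}
\begin{proof}
By Theorem \ref{thmuniq} it is enough to argue along subsequences. By \eqref{eq:energy}, the energies and the masses of $\varpi_k$ are bounded by a constant $A\geq1$. We may thus assume that $u_k\to u$ in $C_{t,loc}(L^2_{loc})$ and a.e. The functions $F_k'(u_k)$ are bounded in $L^{6/p}_{loc}$, so they converge to $f(u)$ in $L^1_{loc}$.

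The densities $q\,\partial_3u_k$ in \eqref{eq:jump}, seen as functions of $(t,x')$, are bounded in $L^2$, and we may assume that they converge weakly. Since $\varphi_k\to\varphi$ uniformly, we obtain (ii). Equation \eqref{eq:jump} also shows that $\partial_tu_k$ is equicontinuous in time with values in $\mathcal D'(\R^3)$, whence the weak convergence at each time.

For bounded $\theta\in\Theta$, the traces $(u_k)_\theta=u_k(0)+\int_0^{\theta}\partial_tu_k\,dt$ converge weakly in $L^2$ to $u_\theta$. Hence $\|\nabla u_\theta\|^2_{L^2}+\|u_\theta\|^2_{L^6}\lesssim A$. This gives (i), because truncating $\theta$ at large values does not change $(\chi u)_\theta$. Property (iii) is proved in the next subsection.
\end{proof}

\subsection{Non concentration for $p=5$}
We adapt the argument of \cite{shst94,blp08} to the sequence $u_k$. After a translation, the point under study is the origin. Since $u(0)\in L^6$ and time may be reversed, it suffices to consider $t<0$. For $t<0<\varepsilon$, set
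$$
\mathcal A_k(t,\varepsilon)=\int_{|x|<\varepsilon-t}e_k(t,x)\,dx+(1+\|\partial_t\varphi\|_\infty)\,\varpi_k([t,\infty)\times\R^3).
$$
Let $t<t'<0$, $R=\varepsilon-t$, $R'=\varepsilon-t'$, and let $U(y)=u_k(\varepsilon-|y|,y)$ be the trace on the backward cone with vertex $(\varepsilon,0)$. By \eqref{eq:stress} and \eqref{eq:fluxdens},
\begin{equation}\label{eq:cone}
\int_{R'<|y|<R}\big(\tfrac12|\nabla U|^2+F_k(U)\big)\,dy+\varpi_k([t,t']\times\R^3)\leq\mathcal A_k(t,\varepsilon)-\mathcal A_k(t',\varepsilon).
\end{equation}
So the functions $\mathcal A_k$ are uniformly bounded, non increasing in $t$ and non decreasing in $\varepsilon$. Along a subsequence they converge at all rational points; let $\ell$ be the infimum of the limits. Given $0<\delta<1/2$, choose a rational point $(t_1,r)$ where the limit is less than $\ell+\delta$. By monotonicity,
\begin{equation}\label{eq:pinch}
|\mathcal A_k(t,\varepsilon)-\ell|\leq\delta\quad\text{for }t_1\leq t<0,\ 0<\varepsilon\leq r\text{ and }k\geq k(t,\varepsilon).
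\end{equation}

Fix $t\in[t_1,0)$. Choose $\varepsilon\leq r$ and $t'$ so close to $0$ that $R'\leq\delta R$, and let $k$ be large. By \eqref{eq:pinch}, the left hand side of \eqref{eq:cone} is at most $2\delta$, and
\begin{equation}\label{eq:outer}
\int_{R<|x|<r-t}e_k(t,x)\,dx=\mathcal A_k(t,r)-\mathcal A_k(t,\varepsilon)\leq2\delta .
\end{equation}
It remains to estimate the potential energy in $|x|<R$. We drop the index $k$ for this computation, and denote by $s$ the time measured from the vertex. The dilation current
$$
j^0=se-x\cdot P+u\,\partial_tu,\qquad j=sP-Sx-u\nabla u
$$
satisfies, by \eqref{eq:jump} and \eqref{eq:stress},
$$
\partial_tj^0+\dive j=4F(u)-uF'(u)-(s\,\partial_t\psi+x\cdot\nabla\psi)\,\varpi\leq CR\,\varpi\quad\text{for }|x|\leq-s\leq R .
$$
On the cone $|x|=-s$ one computes $j^0+j\cdot\frac x{|x|}=-|x|(\partial_\rho U)^2-U\partial_\rho U$, where $\partial_\rho$ is the radial derivative. Set $I(R)=-\int_{|x|<R}j^0_{|s=-R}\,dx$. Integration over the truncated cone gives
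\begin{equation}\label{eq:dil}
I(R)\leq I(R')+\int_{R'<|y|<R}\big(R|\nabla U|^2+|U||\nabla U|\big)\,dy+CR\delta .
\end{equation}
By Hardy's inequality, $|I(R')|\lesssim AR'\leq AR\delta$. For a lower bound on $I(R)$, we use
$$
-j^0\geq Re-\frac R2\Big((\partial_tu)^2+\big(\partial_\rho u+\tfrac u{|x|}\big)^2\Big),\qquad
\int_{|x|<R}\big(\partial_\rho u+\tfrac u{|x|}\big)^2=\int_{|x|<R}(\partial_\rho u)^2+\frac1R\int_{|x|=R}u^2 ,
$$
from which $I(R)\geq R\int_{|x|<R}F(u(t))\,dx-\frac12\int_{|y|=R}U^2$. By the trace inequality on the shell $R/2<|y|<R$, the last integral is at most $C\int_{R'<|y|<R}(R|\nabla U|^2+R^{-1}U^2)$. Thus \eqref{eq:dil} becomes
$$
\int_{|x|<R}F_k(u_k(t))\,dx\lesssim A\delta+R^{-2}\int_{R'<|y|<R}U^2\,dy .
$$
For $k\geq\alpha>0$ we have $U^2\leq\alpha^2+12\alpha^{-4}F_k(U)$. Taking $\alpha^2=\delta^{1/3}/R$, we find that the last term is $O(\delta^{1/3})$. Together with \eqref{eq:outer} and Fatou's lemma, this gives for the limit $u$
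$$
\int_{|x|<r}u^6(t,x)\,dx\lesssim A\delta^{\frac13}\quad\text{for all }t\in[t_1,0).
$$
This proves (iii), and Proposition \ref{propapprox}.

\subsection{Continuity}
Let $(u_0,u_1)\in H^1_0(\Omega_0)\times L^2(\Omega_0)$. Every compact subset of $\OO$ lies in $\OO_k$ for $k$ large, so we can choose data for $u_k$ which converge strongly to $(u_0,u_1)$. Proposition \ref{propapprox} yields an admissible solution $u$. We define $e,P,S$ for $u$ with $F(s)=|s|^{p+1}/(p+1)$. By \eqref{eq:Z} and lower semicontinuity,
\begin{equation}\label{eq:ineq}
\int(e-b\cdot P)(t,x)\,dx\leq\int(e-b\cdot P)(0,x)\,dx\quad\text{for }t\geq0 .
\end{equation}
This functional is the sum of a positive definite quadratic form in $\partial u$ and of the potential energy, and both are weakly lower semicontinuous. Hence \eqref{eq:ineq} and weak continuity imply that $\partial u(t)\to\partial u(0)$ in $L^2$ as $t\downarrow0$. Reversing time, we get continuity at $t=0$ and $\sup_tE(t)\lesssim E(0)$. At any other time, the data of $u$ belong to $H^1_0(\Omega_t)\times L^2(\Omega_t)$, because $\Omega_t$ is Lipschitz. The construction may be restarted from there, and it returns $u$ by Theorem \ref{thmuniq}. Therefore $(u,\partial_tu)\in C(\R,H^1\times L^2)$.

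Let now $u^n$ be solutions whose data converge weakly to those of $u$. Choose $k_n\to\infty$ and approximations $u^n_{k_n}$ which are $1/n$-close to $u^n$ in $C([-n,n],L^2(|x|<n))$, and whose data are $1/n$-close in $H^1\times L^2$. By Proposition \ref{propapprox} they converge to $u$, hence so does $u^n$. The uniform bounds on the energies and on the densities $g$ then give weak convergence at each time, as before.

Assume finally that $\varphi$ has bounded second derivatives, and that the data of $u_k$ converge strongly. The vector fields $\partial_t+b_k\cdot\nabla$, with $b_k=(a,\partial_t\varphi_k+a\cdot\nabla_{x'}\varphi_k)$, are tangent to $\partial\OO_k$, uniformly timelike and uniformly Lipschitz. By \eqref{eq:stress}, $\mathcal H_k(t)-\mathcal H_k(0)=\int_0^t\mathcal R_k$, where
$$
\mathcal H_k=\int(e_k-b_k\cdot P_k)\,dx,\qquad\mathcal R_k=-\int(P_k\cdot\partial_tb_k+S_k:\nabla b_k)\,dx .
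$$
Define $\mathcal H,\mathcal R$ in the same way from $u$ and $\varphi$, and set
$$
\Gamma(t)=\mathcal H(t)-\int_0^t\mathcal R,\qquad d(t)=\limsup_k\big(\|\partial(u_k-u)(t)\|^2_{L^2}+\|F_k(u_k(t))-F(u(t))\|_{L^1}\big).
$$
We expand the quadratic terms around $\partial u$, and observe that $(F(u)-F_k(u_k))_+\to0$ in $L^1_x$. This gives $\limsup(\mathcal H_k-\mathcal H)\geq c\,d$ for all $t$, with $c>0$, and $\limsup|\mathcal R_k-\mathcal R|\leq Cd$ for a.e. $t$. Hence
\begin{equation}\label{eq:defect}
c\,d(t)+\Gamma(t)-\Gamma(0)\leq C\Big|\int_0^td(s)\,ds\Big| .
\end{equation}
As $\Gamma$ is continuous and $d$ is bounded, $d(t)\to0$ as $t\to0$, and then $\Gamma(t)-\Gamma(0)\leq o(|t|)$. The same holds around every time, by restarting. So $\Gamma$ is both non increasing and non decreasing, and \eqref{eq:defect} gives $d=0$ by Gronwall's lemma. Thus the approximations converge strongly at each time whenever their data do. The diagonal argument above, with $u^n_{k_n}$ also close to $u^n$ in $H^1\times L^2$ at time $t$, shows that the flow is strongly continuous.

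\subsection{End of the proof of Theorem \ref{thmglobal}}
Let $\OO$ be a timelike Lipschitz domain. Uniqueness follows from Theorem \ref{thmuniq}. Fix $T$. By compactness, there is $\delta>0$ such that $\OO$ coincides with a model domain in every $D(z_0,4\delta)$ with $|t_0|\leq T$, with uniform constants. If $\Sigma$ is $C^{1,1}$, the model domains can be taken $C^{1,1}$ as well, by cutting off the difference between the graph and its tangent plane.

Suppose that data are given at time $t_0$. For each $x_0\in\delta\mathbb Z^3$, we multiply them by a cut-off equal to $1$ for $|x-x_0|\leq3\delta$ and supported in $|x-x_0|<4\delta$, and we solve on the corresponding model domain. This gives an admissible solution for $\OO$ in $D(z_0,3\delta)$. The intersection of two such sets is a union of double cones based on $t=t_0$, so the local solutions agree there by Theorem \ref{thmuniq}. They define an admissible solution for $|t-t_0|<\delta$.

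Summing the local energy bounds gives $\mathcal E(t)\leq C\mathcal E(t_0)$. The tails of this sum are small uniformly in $t$, and uniformly over compact sets of data. Hence the continuity properties of the previous subsection carry over. Since $\delta$ does not depend on the data, finitely many steps of length $\delta/2$ cover $[-T,T]$, and Theorem \ref{thmglobal} is proved.

\section*{Appendix}
We prove Lemma \ref{lemsmall}. We may take $z_0=0$ and, after multiplying $u$ by a cut-off, assume that $\|\partial_tu\|_{L^\infty_tL^2_x}$ and $\sup_\theta\|\nabla u_\theta\|_{L^2}$ are at most $A$. If $p<5$, then $\frac32(p-1)<6$, and the result follows from the Sobolev and H\"older inequalities.

Let $p=5$. We have to transfer the smallness in (iii) from time slices to all achronal graphs, and we do so through a Morrey norm. Set
$$
\delta=\sup_{|t|<8r}\|u(t)\|_{L^6(|x|<8r)},\qquad\mu^2=\delta^2+A\delta ,
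$$
so that $\mu\to0$ as $r\to0$. Let $\theta\in\Theta$ have a graph which meets $B_r$; then $|\theta|\leq4r$ on $|x|\leq2r$. For $\rho\leq r$ and a.e. $x$,
$$
u_\theta^2(x)\leq\int_{\theta(x)}^{\theta(x)+\rho}\big(\rho^{-1}u^2+2|u\,\partial_tu|\big)(t,x)\,dt .
$$
We integrate over a ball $|x-x_1|<\rho$ with $|x_1|<r$. The times involved lie in an interval of length $3\rho$ contained in $(-8r,8r)$, and at each of them the $L^2$ norm of $u$ on the ball is $O(\rho\delta)$. Therefore
$$
\int_{|x-x_1|<\rho}u_\theta^2\,dx\lesssim\mu^2\rho^2 ,
$$
and the mean of $u_\theta$ on the ball is $O(\mu\rho^{-1/2})$. We now use Hedberg's argument \cite{he72}. Let $\mathcal M$ be the Hardy-Littlewood maximal function of $|\nabla u_\theta|$. Comparing $u_\theta(x_1)$ with this mean gives, for a.e. $|x_1|<r$ and all $\rho\leq r$,
$$
|u_\theta(x_1)|\lesssim\rho\,\mathcal M(x_1)+\mu\rho^{-\frac12}.
$$
The choice $\rho=\min(r,(\mu/\mathcal M(x_1))^{2/3})$ yields $|u_\theta|\lesssim\mu^{2/3}\mathcal M^{1/3}+\mu r^{-1/2}$. By the maximal theorem,
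$$
\int_{|x|<r}u_\theta^6\,dx\lesssim\mu^4A^2+\mu^6 ,
$$
uniformly in $\theta$. This proves the lemma.

\begin{thebibliography}{99}

\bibitem{al01}
S.~Alinhac.
\newblock The null condition for quasilinear wave equations in two space dimensions I.
\newblock {\em Invent. Math.}, 145:597--618, 2001.

\bibitem{bego14}
M.~Beceanu and M.~Goldberg.
\newblock Strichartz estimates and maximal operators for the wave equation in $\R^3$.
\newblock {\em J. Funct. Anal.}, 266:1476--1510, 2014.

\bibitem{bl17}
M.~D. Blair.
\newblock Strichartz and localized energy estimates for the wave equation in strictly concave domains, 2014.
\newblock {\tt arXiv:1411.1453}.

\bibitem{bss09}
M.~D. Blair, H.~F. Smith, and C.~D. Sogge.
\newblock Strichartz estimates for the wave equation on manifolds with boundary.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:1817--1829, 2009.

\bibitem{blm26}
M.~Bonafini, V.~P.~C. Le, and R.~Molinarolo.
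\newblock On fractional semilinear wave equations in non-cylindrical domains, 2026.
\newblock {\tt arXiv:2601.18355}.

\bibitem{blp08}
N.~Burq, G.~Lebeau, and F.~Planchon.
\newblock Global existence for energy critical waves in 3-D domains.
\newblock {\em J. Amer. Math. Soc.}, 21:831--845, 2008.

\bibitem{coba73}
J.~Cooper and C.~Bardos.
\newblock A nonlinear wave equation in a time dependent domain.
\newblock {\em J. Math. Anal. Appl.}, 42:29--60, 1973.

\bibitem{come72}
J.~Cooper and L.~A. Medeiros.
\newblock The Cauchy problem for non linear wave equations in domains with moving boundary.
\newblock {\em Ann. Scuola Norm. Sup. Pisa (3)}, 26:829--838, 1972.

\bibitem{ge70}
R.~Geroch.
\newblock Domain of dependence.
\newblock {\em J. Math. Phys.}, 11:437--449, 1970.

\bibitem{gr90}
M.~G. Grillakis.
\newblock Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity.
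\newblock {\em Ann. of Math. (2)}, 132:485--509, 1990.

\bibitem{he72}
L.~I. Hedberg.
\newblock On certain convolution inequalities.
\newblock {\em Proc. Amer. Math. Soc.}, 36:505--510, 1972.

\bibitem{ho85}
L.~H\"ormander.
\newblock {\em The analysis of linear partial differential operators III}.
\newblock Springer, Berlin, 1985.

\bibitem{ik68}
M.~Ikawa.
\newblock Mixed problems for hyperbolic equations of second order.
\newblock {\em J. Math. Soc. Japan}, 20:580--608, 1968.

\bibitem{in74}
A.~Inoue.
\newblock Sur $\Box u+u^3=f$ dans un domaine noncylindrique.
\newblock {\em J. Math. Anal. Appl.}, 46:777--819, 1974.

\bibitem{ivpl10}
O.~Ivanovici and F.~Planchon.
\newblock On the energy critical Schr\"odinger equation in $3D$ non-trapping domains.
\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 27:1153--1177, 2010.

\bibitem{jmr00}
J.-L. Joly, G.~M\'etivier, and J.~Rauch.
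\newblock Global solutions to Maxwell equations in a ferromagnetic medium.
\newblock {\em Ann. Henri Poincar\'e}, 1:307--340, 2000.

\bibitem{jo61}
K.~J\"orgens.
\newblock Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen.
\newblock {\em Math. Z.}, 77:295--308, 1961.

\bibitem{llt86}
I.~Lasiecka, J.-L. Lions, and R.~Triggiani.
\newblock Nonhomogeneous boundary value problems for second order hyperbolic operators.
\newblock {\em J. Math. Pures Appl. (9)}, 65:149--192, 1986.

\bibitem{lmrs22}
G.~Lazzaroni, R.~Molinarolo, F.~Riva, and F.~Solombrino.
\newblock On the wave equation on moving domains: regularity, energy balance and application to dynamic debonding, 2022.
\newblock {\tt arXiv:2203.03738}.

\bibitem{li64}
J.-L. Lions.
\newblock Une remarque sur les probl\`emes d'\'evolution non lin\'eaires dans des domaines non cylindriques.
\newblock {\em Rev. Roumaine Math. Pures Appl.}, 9:11--18, 1964.

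\bibitem{mms17}
T.~F. Ma, P.~Mar\'{\i}n-Rubio, and C.~M. Surco Chu\~no.
\newblock Dynamics of wave equations with moving boundary.
\newblock {\em J. Differential Equations}, 262:3317--3342, 2017.

\bibitem{na20}
M.~Nakao.
\newblock Existence and decay of finite energy solutions for semilinear dissipative wave equations in time-dependent domains.
\newblock {\em Opuscula Math.}, 40:725--736, 2020.

\bibitem{ra81}
J.~Rauch.
\newblock The $u^5$ Klein-Gordon equation.
\newblock In {\em Nonlinear partial differential equations and their applications}, Res. Notes in Math. 53, pages 335--364. Pitman, 1981.

\bibitem{shst94}
J.~Shatah and M.~Struwe.
\newblock Well-posedness in the energy space for semilinear wave equations with critical growth.
\newblock {\em Internat. Math. Res. Notices}, (7):303--309, 1994.

\bibitem{smso95}
H.~F. Smith and C.~D. Sogge.
\newblock On the critical semilinear wave equation outside convex obstacles.
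\newblock {\em J. Amer. Math. Soc.}, 8:879--916, 1995.

\bibitem{smso07}
H.~F. Smith and C.~D. Sogge.
\newblock On the $L^p$ norm of spectral clusters for compact manifolds with boundary.
\newblock {\em Acta Math.}, 198:107--153, 2007.

\bibitem{st88}
M.~Struwe.
\newblock Globally regular solutions to the $u^5$ Klein-Gordon equation.
\newblock {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)}, 15:495--513, 1988.

\bibitem{yu63}
V.~I. Yudovich.
\newblock Non-stationary flows of an ideal incompressible fluid.
\newblock {\em Zh. Vychisl. Mat. i Mat. Fiz.}, 3:1032--1066, 1963.

\end{thebibliography}
\end{document}
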